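\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\hch}{\widehat{\ch}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
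\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ff}{\mathbf f}
\newcommand{\Hh}{\mathsf H}

\begin{document}
\title{Hodge bundles, Artin $L$-functions and the $R$-genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Maillot and R\"ossler conjectured that the arithmetic Chern characters of
the Hodge bundles of an abelian scheme with multiplication by a number
field are given by logarithmic derivatives of Artin $L$-functions. Using
analytic torsion, they proved this for Dirichlet characters. We prove
their formula for all Artin characters and in all degrees $l\ge2$, when
every signature $(r,s)$ of the action satisfies $\min(r,s)\le1$. This
includes all Hilbert--Blumenthal abelian schemes. The base is an
arbitrary smooth projective variety, and the formula is an equality of
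heights of all cycles, up to logarithms of rational numbers. The proof
does not use analytic torsion. It recovers all the coefficients of the
$R$-genus from the first one.
\end{abstract}

\section{Introduction}

This paper establishes the conjecture of Maillot and R\"ossler for
non-abelian Artin characters and a large class of abelian schemes. The
conjecture grew out of holomorphic analytic torsion, so we start from
there.

Write $\Hh_m=1+\frac12+\dots+\frac1m$. The arithmetic Riemann--Roch
theorem of Gillet and Soul\'e \cite{GS} contains a correction term, the
additive genus attached to
\[
R(x)=\sum_{m\text{ odd}}\bigl(2\zeta'(-m)+\Hh_m\zeta(-m)\bigr)\frac{x^m}{m!}.
\]
Burgos Gil, Freixas i Montplet and Li\c tcanu \cite{BFL} showed that every
real additive genus comes from a theory of analytic torsion, and they
singled out $R$ by means of Bismut's vanishing theorem for de Rham
complexes. They also stressed the problem of understanding why $R$ occurs
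in formulas that do not mention torsion at all, such as the formula of
Bost and K\"uhn \cite{Ku} for the self-intersection of the Hodge bundle of
a modular curve.

The conjecture of Maillot and R\"ossler \cite{MR1,MR2} predicts the
general form of such formulas. Let $S$ be a smooth projective variety over
a number field, and let $A\to S$ be a polarized abelian scheme with
multiplication by a totally real or CM field $K$. Each embedding $\sigma$
of $K$ cuts out of the first Dolbeault cohomology of $A$ a hermitian
vector bundle $\ov H_\sigma=\ov E_\sigma\oplus\ov N_\sigma$, with summands
of types $(1,0)$ and $(0,1)$. Their ranks form the \emph{signature} at
$\sigma$. Suppose that $K/\QQ$ is Galois and that $\chi$ is an irreducible
character of $\Gal(K/\QQ)$ with the parity of $l$. Evaluated on a cycle $Z$
of dimension $l-1$, the conjecture reads
\begin{multline}\label{eq:MR}
\sum_\sigma\chi(\sigma)\bigl(\hch_l(\ov H_\sigma)\mid Z\bigr)\\
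\equiv-\left(\frac1{\chi(1)}\frac{L'(\chi,1-l)}{L(\chi,1-l)}+\frac{\Hh_{l-1}}2\right)
\sum_\sigma\chi(\sigma)\deg\bigl(\ch_{l-1}(E_\sigma)\cap Z\bigr).
\end{multline}
Here $(\,\cdot\mid Z)$ is the height of $Z$, and the congruence is modulo
the $\ov\QQ$-span of the logarithms of primes, which absorbs the choice of
an integral model.

For abelian $K$, Maillot and R\"ossler derived \eqref{eq:MR} from the
equivariant arithmetic Riemann--Roch theorem. That method sees $K$ only
through automorphisms of finite order, so it cannot reach other
characters. For general fields, the results known to us in degree $l\ge2$
are the volume formulas of Yuan \cite{Yu} and Guo \cite{Guo}. They concern
Shimura varieties with a single non-compact factor, and involve only
Dedekind zeta functions and their quotients. A function field analogue was
proved by Feng, Yun and Zhang \cite{FYZ}.

Our main result (Theorem \ref{thm:main}) computes
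$(\hch_l(\ov H_\sigma)\mid Z)$ for every $K$, every $S$, every $Z$ and
every $l\ge2$, provided that the signature $(r,s)$ at $\sigma$ satisfies
$\min(r,s)\le1$. Nothing is assumed at the other embeddings. As a
consequence, \emph{formula \eqref{eq:MR} holds for all $\chi$ and all
$l\ge2$ when all the signatures satisfy $\min(r,s)\le1$} (Theorem
\ref{thm:MR}). This covers every projective subvariety of a Hilbert modular
variety, and of a unitary Shimura variety with any number of places of
signature $(n,1)$.

The proof rests on the following observation. In signature $(n,1)$, the
tautological line bundle $\xi$ on $\PP(E_\sigma)$ is nef and
$\xi^{n+1}=0$. Thus $\xi$ behaves as if it came from a variety of dimension
$n$, although in general there is no such variety. We show that its
arithmetic intersection numbers behave in the same way, once the integral
structure has been corrected at all primes. There are four steps.
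\begin{enumerate}
\item A Wronskian shows that the height attached to $\xi$ is negative by
at most a logarithm (Section \ref{sec:heights}).
\item At each prime $p$ we replace $E_\sigma$ by a nef model. The change
in the intersection numbers is the logarithmic derivative of an Euler
factor at $s=l$ (Section \ref{sec:nef}).
\item After correcting the primes $p\le T$, the line bundle $\xi$ is
within $1/T$ of being semipositive, and within $\log T$ of having
non-negative heights. Since $(\log T)^2/T\to0$, the arithmetic Hodge index
theorem turns these estimates into exact identities (Section
\ref{sec:index}).
\item The identities leave a single constant undetermined. We find it by
joining any curve to a Shimura curve over $\QQ$ inside a larger moduli
space (Section \ref{sec:main}).
\end{enumerate}

For the trivial character this explains the shape of the $R$-genus. The
quotient $\zeta'/\zeta$ measures the failure of the Hodge bundle to be nef
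in positive characteristic, and the harmonic numbers come from projective
space and from the functional equation. Further applications are given in
Section \ref{sec:appl}.

We do not prove the whole conjecture. The degree $l=1$, which corresponds
to Colmez's conjecture \cite{Co}, is not treated, nor are signatures with
$\min(r,s)\ge2$. Moreover, we obtain equalities of heights rather than
equalities in arithmetic Chow groups, and we do not determine the rational
coefficients of the $\log p$.

Concerning normalizations, the factor in \eqref{eq:MR} is half of the one
in \cite{MR2}, because of the $1/2$ in the arithmetic degree. The factor
$1/\chi(1)$ is invisible for Dirichlet characters, and is not displayed in
the introduction of \cite{MR2}. It is needed for agreement with Yuan's
formula (Remark \ref{rem:yuan}).

Two of our ideas have precedents. The Wronskian argument is an arithmetic
relative of Bost's algebraicity criteria and of their use for the
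positivity of Hodge bundles over function fields \cite{Bo}. Norms defined
by $p$-adic periods go back to \cite{Co}, and were used to define heights
on Shimura varieties in \cite{PST}.

\section{Arithmetic intersection numbers and Hodge bundles}

This section fixes our conventions and lists the standard facts that we
use. The number field $k\subset\CC$ is enlarged whenever convenient. Put
$\fL=\sum_p\QQ\log p\subset\RR$, and write $a\equiv b$ if $a-b\in\fL$.

Let $S$ be a smooth, projective, geometrically connected variety over $k$.
A \emph{model} of $S$ is an integral, projective, flat $\OO_k$-scheme $\cS$
with generic fiber $S$. A \emph{cover} of $\cS$ is a projective,
surjective, generically finite morphism from an integral scheme with smooth
generic fiber. An \emph{arithmetic class} $P$ is a polynomial with rational
coefficients in the arithmetic Chern classes of hermitian vector bundles on
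$\cS$. We use the same letter for the underlying class on $S$. If $P$ has
degree $d+1$ and $Z$ is a $d$-dimensional $\QQ$-cycle on $S_{\ov\QQ}$, then
$(P\mid Z)$ is the height of the closure of $Z$, divided by $[k:\QQ]$; see
\cite{BGS} and \cite[\S2.4]{GS}. We put $\langle P\rangle=(P\mid S)$.
Intersection numbers on a cover are divided by the degree of the cover.
Finally, $\ff$ is the trivial line bundle with $\|1\|=e^{-1}$, so that
$\langle\ff P\rangle=\deg P$.

A hermitian line bundle is \emph{semipositive} if its curvature is
non-negative and it is nef on the closed fibers. It is \emph{nef} if, in
addition, all algebraic points have non-negative height. Intersection
numbers of nef line bundles are non-negative. Two models of the same
metrized line bundle are \emph{at distance at most $\delta$} if, on a common
cover, they differ by a vertical divisor lying between
$\pm\sum\delta_p\operatorname{div}(p)$, with $\sum\delta_p\log p\le\delta$.

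\begin{enumerate}
\item[(A1)] Modulo $\fL$, the height $(P\mid Z)$ does not depend on the
models. If the curvature form of $P$ vanishes, then
$(PP'\mid Z)\equiv(P\mid P'\cap Z)$. Indeed, Green currents pair to zero
with $P$, and vertical cycles contribute elements of $\fL$.

\item[(A2)] Let $E'\subset E$ be vector bundles that agree outside $p$ and
carry the same metric. Then $\hch(\ov E)-\hch(\ov E')$ acts as the localized
Chern character of $E/E'$, a class on the fiber at $p$ that is additive in
exact sequences (\cite[\S2.4]{GS}, \cite[\S18.1]{Fu}). For a vector bundle
$\cQ$ on a principal Cartier divisor $\Delta$, this class is
$\ch(\cQ)\cap[\Delta]$.

\item[(A3)] Let $\ov E$ have rank $n$. Let $\pi\colon\PP(E)\to\cS$
parametrize its rank one quotients, and let $\ov\xi$ be the universal
quotient. Put $\sum_j\wh s_j(\ov E)=\wh c(\ov E^\vee)^{-1}$. By \cite{Mo},
\[
\pi_*(\ov\xi^{\,n-1+j})=\wh s_j(\ov E)+\ff\,R_{n,j}(E),
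\]
where $R_{n,j}$ is a universal polynomial of degree $j-1$ in the Chern
classes.

\item[(A4)] In an intersection number of semipositive line bundles, replace
each factor by a semipositive model at distance at most $\delta$. The
number changes by $O(\delta)$, with a constant depending only on the generic
fibers.

\item[(A5)] (Hodge index theorem, \cite{YZ}.) Let $m=\dim S$. If $\ov L$ is
nef, $L$ is big and $L^{m-1}D=0$, then
$\langle\ov L^{m-1}\ov D^2\rangle\le0$.
\end{enumerate}

\begin{definition}
Let $K$ be a totally real or CM field, and assume that $k$ contains its
Galois closure. A \emph{$K$-family} over $S$ is a polarized abelian scheme
$f\colon A\to S$ with an action of $\OO_K$ on which the Rosati involution is
complex conjugation. For $\sigma\colon K\to k$, we denote by $E_\sigma$ and
$N_\sigma$ the $\sigma$-eigenbundles of $f_*\Omega^1_{A/S}$ and
$R^1f_*\OO_A$, and we put $H_\sigma=E_\sigma\oplus N_\sigma$. The
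\emph{signature} at $\sigma$ is $(\rk E_\sigma,\rk N_\sigma)$.
\end{definition}

At each complex place, the polarization induces a form $\psi$ on the first
Betti cohomology. We endow $H^{1,0}$ and $H^{0,1}$ with the metric
$\|\alpha\|^2=|\psi(\alpha,\ov\alpha)|/2\pi$. The following properties are
classical.
\begin{enumerate}
\item[(H1)] The polarization gives an isometry
$\ov N_\sigma\cong\ov E_{\ov\sigma}^\vee$.
\item[(H2)] The tautological quotient on $\PP(E_\sigma)$ has non-negative
curvature, by Griffiths' curvature formula.
\item[(H3)] The Chern forms of $\ov H_\sigma$ vanish in positive degree.
Indeed, its curvature is $-(\theta+\theta^*)^2$, where $\theta$ is the Higgs
field, and even powers of a matrix of $1$-forms have trace zero.
\item[(H4)] The line bundle $\det H_\sigma$ is torsion on $S$. Indeed, it is
flat, and its monodromy consists of algebraic integers all of whose
conjugates have absolute value one.
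\end{enumerate}

For a prime $p$ unramified in $K$, let $\Fr_p$ be the class of arithmetic
Frobenius elements in the Galois closure of $K$. For fixed $\sigma$ and
$l\ge2$ we introduce the real cohomology classes
\begin{equation}\label{eq:beta}
\beta_{l,p}=\sum_{i\ge1}\frac{\log p}{p^{il}}\avg_{\phi\in\Fr_p}
\ch_{l-1}(E_{\phi^i\sigma}),\qquad\beta_l=\sum_p\beta_{l,p}.
\end{equation}
The average is periodic in $i$, so the degree of $\beta_{l,p}$ on a cycle
lies in $\QQ\log p$. Hence finitely many primes may be omitted from
$\beta_l$ in any congruence.

\section{A lower bound for heights}\label{sec:heights}

The height attached to a nef line bundle becomes bounded below after adding
$1/T$ times an ample height. We show here that, for Hodge bundles, the
bound depends only logarithmically on $T$.

\begin{proposition}\label{prop:log}
Let $A\to S$ be a $K$-family with $[K:\QQ]>2$. Let $\ov\xi$ be the
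tautological quotient on $V=\PP(E_\sigma)$, and let $\ov M$ be arithmetically
ample on a model of $V$. There is a constant $c$ such that
\begin{equation}\label{eq:log}
h_{\ov\xi}(y)+\frac1T\,h_{\ov M}(y)\ge-c\log T
\qquad\text{for all }y\in V(\ov\QQ),\ T\ge2.
\end{equation}
\end{proposition}

\begin{proof}
Put $X=A\times_SV$. The inclusion of $\xi^{-1}$ in the Lie algebra of $A$
defines a line subbundle of $T_X$. Its leaves are the translates of
one-parameter subgroups of the fibers $A_y$. Let $G_y\subset A_y$ be the
Zariski closure of the leaf through the origin. It is the smallest abelian
subvariety tangent to the line $\xi_y^{-1}$. This line is stable under
$\OO_K$, hence so is $G_y$. Therefore $2\dim G_y\ge[K:\QQ]$, and
$\dim G_y\ge2$.

Embed $X$ in a projective space by a line bundle $L$. Fix $m\ge2$ and put
$\nu=\binom{m+2}2$. Since $\dim G_y\ge2$, there are $\nu$ monomials
$s_1,\dots,s_\nu$ of degree $m$ that are linearly independent on $G_y$.
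Trivialize $L$ locally, and let $\partial$ be a local generator of
$\xi^{-1}$. The Wronskians $\det(\partial^is_j)_{0\le i<\nu,\,1\le j\le\nu}$
glue to a section
\[
w\in H^0\bigl(X,L^{m\nu}\otimes\xi^{\nu(\nu-1)/2}\bigr).
\]
The $s_j$ are linearly independent on the leaf, so $w$ does not vanish
identically on $G_y$. Choose a torsion point $z\in G_y$ with $w(z)\ne0$.

We now bound $w$. Fix a finite affine cover of $X$ that trivializes $L$ and
$\xi$, together with generators $u_1,\dots,u_e$ of each coordinate ring. By
\cite[\S2.2, \S2.6]{BG} there are constants $C_v\ge1$, equal to $1$ for
almost all places $v$, with the following property. Every $v$-adic point of
$X$ lies in a chart where the $u_a$ and the trivializing sections have norm
at most $C_v$. In each chart, the projective coordinates and the
$\partial u_a$ are fixed polynomials in the $u_a$. By the Leibniz rule,
$\partial^is_j$ is a polynomial in the $u_a$ of degree $O(m+i)$. After
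enlarging finitely many $C_v$, its value at the given point is at most
$C_v^{m+i}$ if $v$ is finite, and at most $C_v^{m+i}(m+i)^i$ if $v$ is
infinite. Since $m,i\le\nu$, the weighted sum over all places of
$\log\sup\|w\|_v$ is at most $c_1\nu^2\log\nu$, where $c_1$ is independent of
$m$ and of the monomials. Computing the height of $z$ with the section $w$
gives
\[
m\nu\,h_L(z)+\tfrac12\nu(\nu-1)\,h_{\ov\xi}(y)\ge-c_1\nu^2\log\nu .
\]
The canonical height of $z$ is zero. Hence the theorem of Silverman and Tate
\cite[Thm.~A]{Si} gives $h_L(z)\le c_2(h_{\ov M}(y)+1)$. It follows that
\[
h_{\ov\xi}(y)+\frac{4c_2}{m}\,h_{\ov M}(y)\ge-c_3\log m,
\]
and it remains to take $m$ of size $4c_2T$.
\end{proof}

\section{Nef models of Hodge bundles}\label{sec:nef}

Hodge bundles need not be nef in positive characteristic. In this section
we repair this defect one prime at a time, and compute the effect on
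intersection numbers.

Here and in the next section, $K\subset k$ is a Galois CM field of degree
greater than $2$, and $A\to S$ is a $K$-family of signature $(n,1)$ at
$\sigma$, with $n\ge1$. Choose a model $\cS$ and a finite set of primes
$\cP$, containing $2$, $3$ and the primes ramified in $K$, such that the
family extends to $\cS[1/\cP]$. The Hodge bundles then extend canonically to
$\cS[1/\cP]$. After a blow-up, we extend them in some way to $\cS$. We
abbreviate
\[
E=E_\sigma,\quad N=N_\sigma,\quad g_l=\hch_l(\ov E\oplus\ov N),\quad
\wh x=-\wh c_1(\ov N),\quad x=-c_1(N).
\]
In terms of Chern roots, one sees that
\begin{equation}\label{eq:segre}
\wh s(\ov E)=(1+\wh x)\exp\Bigl(\sum_{l\ge1}(l-1)!\,g_l\Bigr).
\end{equation}
By (H3), it follows that $s(E)=1+x$ at the level of forms.

\begin{lemma}\label{lem:bad}
\begin{enumerate}
\item[(i)] After replacing $\cS$ by a cover, the extension of $E$ can be
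chosen to be nef on the fibers at all $p\in\cP$.
\item[(ii)] There is an ample line bundle $M_0$ on $\cS$ such that
$p\xi+\pi^*M_0$ is nef on the fiber of $\PP(E)$ at every $p\notin\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use a construction of Pilloni and Stroh \cite[\S1]{PS}. Start with a
projective toroidal compactification of the Siegel moduli scheme at $p$. Add
a level structure of large $p$-power order, normalize, and blow up in the
special fiber. On the resulting scheme, the Hodge bundle has a locally free
subsheaf $\omega^{\rm mod}$ that agrees with it outside $p$. On the reduced
special fiber, $\omega^{\rm mod}$ is generated by the sections coming from
the Hodge--Tate map, so it is nef there.

After a cover, $A$ is isogenous to a principally polarized abelian scheme,
and $\cS\otimes\ZZ_{(p)}$ maps to the scheme above. On the generic fiber, $E$
is a quotient of the pull-back of $\omega^{\rm mod}$. We extend $E$ as the
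image of this pull-back, and make it locally free by a further blow-up. A
quotient of a nef bundle is nef.

(ii) In characteristic $p$, the conjugate filtration exhibits the Frobenius
pull-back of $E$ as a quotient of $H^1_{\rm dR}(A/\cS)$. Choose $M_0$ so that
$H^1_{\rm dR}\otimes M_0$ is globally generated on $\cS[1/\cP]$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $p\notin\cP$. On some cover of $\cS$ there is a locally free sheaf
$E^\natural$, with $p^{2/p}E\subset E^\natural\subset E$, that is nef on the
fiber at $p$ and has the following property. There is a real number
$\beta_{1,p}$ such that, for all $j\ge2$ and all arithmetic classes $P$ on
$\cS$ of complementary degree,
\begin{equation}\label{eq:local}
\bigl\langle(\wh s_j(\ov E^\natural)-\wh s_j(\ov E))P\bigr\rangle
=\deg\bigl(((j-1)!\,\beta_{j,p}+(j-2)!\,x\beta_{j-1,p})P\bigr).
\end{equation}
\end{proposition}

\begin{proof}
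Put $a=2/p<1/2$ and $r=n+1$. Let $\cS^+$ be the normalization of $\cS$ in an
algebraic closure of its function field, and fix compatible roots
$p^{1/p^i}$. Finitely presented objects on $\cS^+$ descend to covers of $\cS$.
The fiber at $p$ is a disjoint union indexed by the primes $\fp\mid p$ of
$K$. On the part above $\fp$, we write $\phi\in\Gal(K/\QQ)$ for the Frobenius
element of $\fp$.

\smallskip\noindent\emph{Step 1: the Dieudonn\'e module.}
Let $R$ be the $p$-adic completion of the ring of an affine open subset of
$\cS^+[1/\cP]$. It is $p$-torsion free, and Frobenius induces a bijection
$R/p^{1/p}\to R/p$. Hence it is perfectoid \cite[Lemma~3.10]{BMS}. Its tilt
$R^\flat$ is a perfect ring with $R^\flat/t=R/p$, where
$t=(p,p^{1/p},\dots)$. Let $\DD$ be the reduction modulo $p$ of the first
prismatic cohomology of $A_R$ over $A_{\inf}(R)$. By \cite[Thm.~1.8]{BS} and
\cite[\S4.5]{AL}, it is a finite projective $R^\flat$-module, compatible with
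base change. It has an injective semilinear Frobenius $\varphi$, and there
are functorial identifications
\begin{equation}\label{eq:HT}
t\DD\subset\varphi(\DD),\qquad
\varphi(\DD)/t\DD=H^1(A_R,\OO)/p,\qquad
\DD/\varphi(\DD)=H^0(A_R,\Omega^1)/p .
\end{equation}
Moreover, $\DD$ is the contravariant Dieudonn\'e module of $A[p^\infty]$,
reduced modulo $p$.

Let $T_pA$ be the Tate module of the geometric generic fiber, and put
$\Lambda=\Hom(T_pA,\mathbb F_p)$. Since $\cS^+$ is normal, the elements of
$T_pA$ define homomorphisms $\QQ_p/\ZZ_p\to A[p^\infty]$ over $R$. They induce
a map $\DD\to\Lambda\otimes R^\flat$ that commutes with $\varphi$ and $\OO_K$.
It becomes an isomorphism after inverting $t$. Indeed, this can be checked at
the points $R\to\OO_C$, with $C$ complete and algebraically closed, where it
is the \'etale comparison theorem (\cite[Thm.~14.4.1]{SW},
\cite[Lemma~4.26]{BMS}). We thus view $\DD$ inside $\Lambda\otimes R^\flat$.

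If $t^b\Lambda\subset\DD$, then $t^{1+b}\Lambda\subset\varphi(\DD)$, and so
$t^{(1+b)/p}\Lambda\subset\DD$. Under iteration the exponent tends to
$1/(p-1)<a$. Hence $t^a\Lambda\subset\DD$. The modules
$\DD_i=\varphi^{-i}(\DD)$ therefore satisfy
\[
\DD_{i-1}\subset\DD_i,\qquad
t^{a/p^i}\Lambda\otimes R^\flat\subset\DD_i\subset\Lambda\otimes R^\flat .
\]
The perfect ring $\OO_K/p$ maps to $R^\flat$, so all these modules split into
eigenspaces. The map $\varphi$ sends the $\tau$-eigenspace to the
$\phi\tau$-eigenspace. Fix a basis of the $\sigma$-eigenspace of
$\Lambda\otimes\OO_K/p$; it has $r$ elements.

\smallskip\noindent\emph{Step 2: lattices in characteristic zero.}
The images of the $\DD_{i,\sigma}$ in $(R/p)^r$ glue to a subsheaf of
$(\OO/p)^r$ on $\cS^+$. Let $\cD_i\subset\OO^r$ be its preimage. We claim that
$\cD_i$ is locally free. Locally, $\DD_{i,\sigma}$ is the image of a square
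matrix $U$, and $UU'=t^a$ for some $U'$. Lifting the reductions of these
matrices gives $\tilde U\tilde U'=p^a(1+p^{1-a}U'')$. Thus, near the special
fiber, the image of $\tilde U$ contains $p^a\OO^r$ and equals $\cD_i$. This
proves the claim.

Since $p\OO^r\subset p^{1-a}\cD_i$, we have
$\cD_i/p^{1-a}=\DD_{i,\sigma}/t^{1-a}$. Together with \eqref{eq:HT}, this gives
the following.
\begin{enumerate}
\item[(a)] There is an exact sequence
$0\to N/p^{1-a}\to\cD_0/p^{1-a}\to E/p^{1-a}\to0$.
\item[(b)] For $i\ge1$, the sheaf $\cQ_i=\cD_i/\cD_{i-1}$ is a vector bundle on
the divisor $p^{1/p^i}=0$. On the reduced special fiber, its $i$-th Frobenius
pull-back is $E_{\phi^i\sigma}$.
\item[(c)] We have $p^{a/p^i}\OO^r\subset\cD_i$. On the reduced special fiber,
the $i$-th Frobenius pull-back of $\cD_i$ is an extension of $E_{\phi^i\sigma}$
by $N_{\phi^i\sigma}$.
\end{enumerate}
Any finite part of these data descends to a cover of $\cS$, and persists on
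all further covers.

\smallskip\noindent\emph{Step 3: the nef model.}
Let $E^\natural\subset E$ be the preimage of the image of
$p^a\OO^r\to\cD_0\to E/p^{1-a}$. It contains $p^aE$, because
$p^a\cD_0\subset p^a\OO^r$. Blow up the zeroth Fitting ideal of $E/E^\natural$,
and define $E^\natural$ by the same rule on the blow-up. It is then locally
free. Since $p^{1-a}E\subset p^{1-2a}E^\natural$, the free sheaf $p^a\OO^r$
surjects onto $E^\natural/p^{1-2a}$. Thus $E^\natural$ is nef on the special
fiber.

Let $N^\natural$ be the kernel of the map $N\to\cD_0/p^a\OO^r$ given by (a).
We obtain an exact sequence
\begin{equation}\label{eq:seq}
0\to N/N^\natural\to\cD_0/p^a\OO^r\to E/E^\natural\to0 .
\end{equation}
The last two terms have projective dimension at most one, so $N^\natural$ is
locally free. Define $g_l^\natural$ and $\wh x^\natural$ from $E^\natural$ and
$N^\natural$, and put $v_l=g_l^\natural-g_l$.

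For $m\ge1$, both $g_m$ and $g_m^\natural$ act as zero on rational cycle classes
of the special fiber. For $g_m$, the conjugate filtration gives
$\ch_m(H_{\phi\tau})=p^m\ch_m(H_\tau)$ there, and $\phi$ has finite order. For
$g_m^\natural$, the sequence \eqref{eq:seq} and (a) show that
$[E^\natural]+[N^\natural]=r$ in $K_0$ of the reduced special fiber. By (A2), any
product of $v_l$ or $\wh x^\natural-\wh x$ with $g_m$ or $g_m^\natural$ is therefore
numerically zero. Subtracting the identities \eqref{eq:segre} for $E^\natural$
and for $E$, we find numerically
\begin{equation}\label{eq:diff}
\wh s_j(\ov E^\natural)-\wh s_j(\ov E)=(j-1)!\,v_j+(j-2)!\,\wh x\,v_{j-1}
\qquad(j\ge2).
\end{equation}

\smallskip\noindent\emph{Step 4: the Euler factor.}
By \eqref{eq:seq} and (A2), for every $I\ge1$ the class $v_l$ is the degree $l$
part of the localized Chern character of
\[
\sum_{i=1}^I[\cQ_i]+[\OO^r/\cD_I]-[\OO^r/p^a].
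\]
We intersect each term with an arithmetic class $P$ on $\cS$. The last term
contributes zero if $l\ge2$, and a constant multiple of $\deg P$ if $l=1$.

The divisor in (b) is $p^{-i}$ times the special fiber, and
$\ch_{l-1}(\cQ_i)=p^{-i(l-1)}\ch_{l-1}(E_{\phi^i\sigma})$ on it. By flatness,
degrees on the special fiber can be computed on $S$. The primes $\fp\mid p$
have equal weights. Hence $\cQ_i$ contributes
\[
\frac{\log p}{p^{il}}\avg_{\phi\in\Fr_p}\deg\bigl(\ch_{l-1}(E_{\phi^i\sigma})P\bigr).
\]

It remains to see that the contribution of $\OO^r/\cD_I$ tends to zero. Give
$\OO^r$ and $\cD_I$ the trivial metric. They define two models of $\OO(1)$ on
$\PP^{r-1}\times S$. By (c), these models are at distance at most
$ap^{-I}\log p$. Again by (c), both become semipositive after adding an
arithmetically ample line bundle of $\cS$ that is independent of $I$. By (A3),
$\langle\hch_l(\ov\cD_I)P\rangle$ is a fixed linear combination of intersection
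numbers of line bundles on fiber products of projective bundles. So (A4) shows
that it converges to $\langle\hch_l(\ov\OO^r)P\rangle$.

Thus $\langle v_lP\rangle=\deg(\beta_{l,p}P)$ for all $l\ge1$, with a suitable
constant $\beta_{1,p}$. Now \eqref{eq:local} follows from \eqref{eq:diff}.
\end{proof}

\section{A limit form of the Hodge index theorem}\label{sec:index}

We now pass from estimates to identities. The first statement is not specific
to Hodge bundles.

\begin{proposition}\label{prop:index}
Let $V$ have dimension $m\ge2$. Let $\ov\xi$ and $\ov M$ be hermitian line
bundles on a model of $V$, with $\ov M$ and $\ov M+\ov\xi$ arithmetically ample.
Assume that $\xi$ is nef on $V$, that $\xi^m=0$, and that \eqref{eq:log} holds.
For all large integers $T$, let $\ov\xi_T$ be a model of $\ov\xi$ on a cover, at
distance at most $c\log T$ from $\ov\xi$, such that $\ov\xi_T+\ov M/T$ is
semipositive. Then:
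\begin{enumerate}
\item[(i)] $\langle\ov\xi_T^{\,m+1}\rangle\to0$ as $T\to\infty$.
\item[(ii)] If $\xi^{m-1}M>0$, then $\langle\ov\xi_T^{\,m}\ov D\rangle\to0$ for
every hermitian line bundle $\ov D$ with $\xi^{m-1}D=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eta=2/T$, $W=2c\log T$ and $\ov L=\ov\xi_T+\eta\ov M+W\ff$. The hypotheses
imply that $\ov L-\ov M/T$ is nef. Hence $\ov L$ is nef and $L$ is big.

The line bundles $\ov\xi_T+\ov M$ and $\ov\xi+\ov M$ are semipositive and at
distance at most $W$. Also, $\ov D$ is a difference of fixed semipositive line
bundles. By (A4), every intersection number of $\ov\xi_T$, $\ov M$ and $\ov D$ is
$O(W)$. Moreover $L^m=O(\eta)$, and in case (ii) $L^{m-1}D=O(\eta)$. Expanding,
we obtain
\begin{equation}\label{eq:expand}
\langle\ov L^{m+1}\rangle=\langle\ov\xi_T^{\,m+1}\rangle+O(\eta W),\qquad
\langle\ov L^m\ov D\rangle=\langle\ov\xi_T^{\,m}\ov D\rangle+O(\eta W).
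\end{equation}

Consider the bilinear form $B(y,z)=\langle\ov L^{m-1}yz\rangle$. By (A5) it is
negative semidefinite on the hyperplane $\ff^\perp$, so it has at most one
positive direction. Since
$B(\ov M,\ov M)\ge T^{1-m}\langle\ov M^{m+1}\rangle>0$, it is negative
semidefinite on $\ov M^\perp$. Put
\[
\kappa=\frac{\langle\ov L^m\ov M\rangle}{L^{m-1}M}\ge0,\qquad
y=\ov L-\kappa\ff\in\ov M^\perp .
\]
Then $B(y,y)=\langle\ov L^{m+1}\rangle-2\kappa L^m\le0$. Because $\xi$ is nef,
we have $L^m=L^m-\xi^m\le m\eta L^{m-1}M$. Hence
$\kappa L^m\le m\eta\langle\ov L^m\ov M\rangle=O(\eta W)$. As
$\langle\ov L^{m+1}\rangle\ge0$, we conclude that
\[
\langle\ov L^{m+1}\rangle=O(\eta W),\qquad B(y,y)=O(\eta W).
\]
The first estimate proves (i).

In case (ii), $L^{m-1}M\ge\xi^{m-1}M$ is bounded below, so $\kappa=O(W)$. For the
same reason there is $\kappa'=O(W)$ such that $z=\ov D-\kappa'\ff$ lies in
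$\ov M^\perp$. We have
\begin{align*}
B(z,z)&=\langle\ov L^{m-1}\ov D^2\rangle-2\kappa'L^{m-1}D=O(W),\\
B(y,z)&=\langle\ov L^m\ov D\rangle-\kappa L^{m-1}D-\kappa'L^m
=\langle\ov L^m\ov D\rangle+O(\eta W).
\end{align*}
The Cauchy--Schwarz inequality on $\ov M^\perp$ gives $B(y,z)=O(W\sqrt\eta)$,
which tends to zero. Together with \eqref{eq:expand}, this proves (ii).
\end{proof}

We return to the family and the notation of Section \ref{sec:nef}.

\begin{proposition}\label{prop:relations}
\begin{enumerate}
\item[(i)] If $\dim S=j-1\ge2$, then
\[
\langle\wh s_j(\ov E)\rangle+\deg\bigl(R_{n,j}(E)+(j-1)!\,\beta_j+(j-2)!\,x\beta_{j-1}\bigr)\equiv0 .
\]
\item[(ii)] Let $S$ be a surface on which $x$ is not numerically trivial, and let
$D$ be a divisor with $x\cdot D=0$. Then
$(\wh s_2(\ov E)\mid D)+\beta_2\cdot D\equiv0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both statements may be checked on a cover, so we assume that $E$ is as in Lemma
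\ref{lem:bad}(i). Let $V=\PP(E)$ and $m=\dim V$. By (H2), $\xi$ is nef on $V$.
Since $s(E)=1+x$ and $\dim S\ge2$, we have $\xi^m=0$. Choose $\ov M$ so that
$\ov M$ and $\ov M+\ov\xi$ are arithmetically ample and $M-\pi^*M_0$ is nef on the
closed fibers.

For $T>\max\cP$, apply Proposition \ref{prop:local} successively to all primes
$p\le T$ outside $\cP$. This produces a model $E_T$ of $E$ on a cover, and hence
a model $\ov\xi_T$ of $\ov\xi$. Its distance to $\ov\xi$ is at most
$\sum_{p\le T}2p^{-1}\log p=O(\log T)$. It has non-negative curvature and is nef
on the fibers at $p\le T$. By Lemma \ref{lem:bad}(ii), $\xi_T+M/T$ is nef on the
remaining fibers. In view of Proposition \ref{prop:log}, all the hypotheses of
Proposition \ref{prop:index} hold.

In case (i), (A3) and \eqref{eq:local} show that
$\langle\ov\xi_T^{\,m+1}\rangle$ is the left hand side of the asserted congruence,
with the sums over $p$ restricted to $p\le T$, $p\notin\cP$. We let $T\to\infty$.

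In case (ii) we have $m=n+1$ and $\pi_*\xi^n=x$. Thus $\xi^nM>0$ and
$\xi^n\pi^*D=0$. Extend $\OO(D)$ to a hermitian line bundle $\ov D$ on a model,
which we may take to be $\cS$. The classes $R_{n,2}(E)$ and $x\beta_{1,p}$ are
multiples of $x$, so they have degree zero on $D$. Therefore
\[
\langle\ov\xi_T^{\,m}\pi^*\ov D\rangle
=\langle\wh s_2(\ov E)\ov D\rangle+\sum_{p\le T,\ p\notin\cP}\beta_{2,p}\cdot D .
\]
The left hand side tends to zero. The form $s_2(\ov E)$ vanishes, so
$\langle\wh s_2(\ov E)\ov D\rangle\equiv(\wh s_2(\ov E)\mid D)$ by (A1).
\end{proof}

\section{The arithmetic Chern character}\label{sec:main}

We can now state the central theorem. We denote Euler's constant by $\gamma$,
and put
\[
a_l=\tfrac12\Hh_{l-1}-\gamma-\log2\pi .
\]

\begin{theorem}\label{thm:main}
Let $K$ be a totally real or CM field, and let $A\to S$ be a $K$-family. Let
$\sigma$ be an embedding whose signature $(r,s)$ satisfies $\min(r,s)\le1$. Let
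$l\ge2$, let $Z$ be a cycle of dimension $l-1$ on $S_{\ov\QQ}$, and put
$u(\tau)=\deg(\ch_{l-1}(E_\tau)\cap Z)$. Then
\begin{equation}\label{eq:main}
\bigl(\hch_l(\ov H_\sigma)\mid Z\bigr)\equiv a_l\,u(\sigma)
-\sum_p\sum_{i\ge1}\frac{\log p}{p^{il}}\avg_{\phi\in\Fr_p}u(\phi^i\sigma).
\end{equation}
\end{theorem}

We prepare the proof with some reductions and three lemmas.

For a CM field $K'\supset K$, the scheme $A\otimes_{\OO_K}\OO_{K'}$, polarized by
means of the trace form, is a $K'$-family. Its bundle $\ov H_{\sigma'}$ is
$\ov H_{\sigma'|K}$, up to a constant factor in the metric at each complex place.
By (H3), such a factor does not affect $\hch_l$ for $l\ge2$. So we may assume that
$K$ is a Galois CM field of degree greater than $2$ that contains an imaginary
quadratic field $K_0$.

By (H1) and (H3), replacing $\sigma$ by $\ov\sigma$ multiplies both sides of
\eqref{eq:main} by $(-1)^l$. Neither side changes modulo $\fL$ under isogenies
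that respect the $K$-action and, up to a rational factor, the polarization. Nor do
they change when $A$ is multiplied by a constant abelian variety with complex
multiplication by $K$. Hence we may assume that the signature at $\sigma$ is
$(n,1)$, with $n\ge1$.

We use the notation of Section \ref{sec:nef}, and put
\[
e_l(Z)=(g_l\mid Z)+\deg(\beta_l\cap Z).
\]
In cohomology, $(l-1)!\ch_{l-1}(E)=(-1)^lx^{l-1}$. So we have to prove that
\begin{equation}\label{eq:goal}
(l-1)!\,e_l(Z)\equiv(-1)^la_l\deg(x^{l-1}\cap Z).
\end{equation}

\begin{lemma}\label{lem:formal}
Let $\ov E$ and $\ov N$ be any hermitian bundles of ranks $n$ and $1$ whose sum
satisfies {\rm(H3)} and {\rm(H4)}.
\begin{enumerate}
\item[(i)] There is $b\in\RR$ such that
$(\wh s_2(\ov E)\mid Z)\equiv(g_2\mid Z)+b\deg(x\cap Z)$ for all $1$-cycles $Z$.
\item[(ii)] Let $j\ge3$. Suppose that, for $2\le l<j$, we have $(g_l\mid Z')\equiv0$
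whenever $Z'$ is numerically trivial. Then, for all $Z$ of dimension $j-1$,
\[
(\wh s_j(\ov E)\mid Z)\equiv(j-1)!\,(g_j\mid Z)+(j-2)!\,(g_{j-1}\mid x\cap Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A power of $\det(E\oplus N)$ has a nowhere vanishing section on $S$. Its norm is
constant at each complex place, because the curvature is zero. Hence there is $b$
such that $(g_1\mid Z')\equiv b\deg Z'$ for all $0$-cycles $Z'$. Now expand
\eqref{eq:segre} in degree $j\ge2$. A term of the form $g_lg_mP$ has $l<j$, and by
(A1) its height is congruent to $(g_l\mid\ch_m(E\oplus N)P\cap Z)$. This last
cycle is numerically trivial, so the term may be dropped. What remains is
$(j-1)!\,g_j+(j-2)!\,\wh xg_{j-1}$, and we apply (A1) once more.
\end{proof}

\begin{lemma}\label{lem:curve}
There is a $K$-family $A_0$ over a projective curve $C_0$, of signature $(1,1)$ at
all embeddings, such that $\deg x>0$ and $e_2(C_0)\equiv a_2\deg x$.
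\end{lemma}

\begin{proof}
Choose an indefinite division quaternion algebra over $\QQ$ that contains $K_0$.
Let $C_0$ be an associated connected Shimura curve of neat level, with universal
abelian surface $A_1$. For a suitable polarization, $A_1$ is a $K_0$-family of
signature $(1,1)$. Let $\ov\omega=\ov E_\sigma+\ov E_{\ov\sigma}$ be the determinant of
its Hodge bundle. Up to a rational factor, its metric is
$\|\alpha\|^2=(2\pi)^{-2}|\int\alpha\wedge\ov\alpha|$. The formula of Kudla, Rapoport
and Yang \cite[Thm.~1.0.5]{KRY}, in the form recalled in \cite[\S1.2]{Yu}, gives
\[
\frac{\langle\ov\omega^2\rangle}{2\deg\omega}\equiv-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12 .
\]
The quaternionic action identifies $E_\sigma$ with $E_{\ov\sigma}$, and their curvature
forms are the same invariant form. Thus
$\langle(\ov E_\sigma-\ov E_{\ov\sigma})^2\rangle\equiv0$ by (A1). By (H1),
$g_2=\frac12(\ov E_\sigma^2+\ov E_{\ov\sigma}^2)$. Hence
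$\langle g_2\rangle\equiv\frac14\langle\ov\omega^2\rangle$, while
$\deg x=\frac12\deg\omega$.

Put $A_0=A_1\otimes_{\OO_{K_0}}\OO_K$. All its bundles $E_\tau$ have the same degree, so
\[
\frac{e_2(C_0)}{\deg x}\equiv-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12-\frac{\zeta'(2)}{\zeta(2)}.
\]
By the functional equation, the right hand side equals $a_2$.
\end{proof}

\begin{lemma}\label{lem:link}
Let $A$ be a $K$-family of signature $(n,1)$ at $\sigma$ over a projective curve $C$.
There exist a $K$-family $\mathcal A$ of signature $(n',1)$ at $\sigma$ over a smooth
projective surface $S'$, and morphisms to $S'$ from finite covers of $C$ and $C_0$,
with the following property. The two pull-backs of $\mathcal A$ are isogenous, as
$K$-families, to the products of $A$ and of $A_0$ with constant CM abelian varieties.
\end{lemma}

\begin{proof}
The first rational homology groups of fibers of $A$ and $A_0$ are skew-hermitian spaces
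$U_1$ and $U_0$ over $K$. Choose a skew-hermitian space $U_1'$ such that
$U=U_1\oplus U_1'$ has dimension at least $3$, has signature $(n',1)$ at $\sigma$, and is
indefinite at all places. By Landherr's classification of hermitian forms,
$U\cong U_0\oplus U_0'$ for some $U_0'$.

Decompose $U_1'$ and $U_0'$ into orthogonal lines. Each line is the homology of a
polarized abelian variety over $\ov\QQ$ with complex multiplication by $K$. After
multiplying $A$ and $A_0$ by these abelian varieties, both families have rational
homology $U$. Fix an integral $\OO_K$-lattice in $U$ and a neat level, and let $X$ be the
corresponding connected fine moduli space over $\ov\QQ$. After finite covers and
isogenies, the two families are classified by morphisms to $X$. Let $Y\subset X$ be the
union of their images. It is projective, of dimension one.

The boundary of the Baily--Borel compactification $X^*$ has codimension at least
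$\frac12[K:\QQ](\dim_KU-1)\ge4$. Intersect $X^*$ with $\dim X-2$ general hypersurfaces of
large degree that contain $Y$. By Bertini's theorem on $X^*\setminus Y$, the result is an
irreducible projective surface that contains $Y$ and avoids the boundary. Let $S'$ be a
resolution of this surface. After further finite covers, both curves lift to $S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove \eqref{eq:goal} by induction on $l$.

For $l=2$, we may assume that $Z=S$ is a curve $C$. Apply Lemma \ref{lem:link}, and let
$Z_1$ and $Z_0$ be the direct images in $S'$ of the covers of $C$ and $C_0$. By the
invariance properties noted above, it is enough to prove \eqref{eq:goal} for $Z_1$. By
Lemma \ref{lem:curve}, it holds for $Z_0$, and $x\cdot Z_0>0$. The divisor
\[
D=(x\cdot Z_0)Z_1-(x\cdot Z_1)Z_0
\]
satisfies $x\cdot D=0$. Proposition \ref{prop:relations}(ii) and Lemma
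\ref{lem:formal}(i) give $e_2(D)\equiv0$. Hence $e_2(Z_1)\equiv a_2\,x\cdot Z_1$.

Now let $j\ge3$, and assume \eqref{eq:goal} for $2\le l<j$. Then the hypothesis of Lemma
\ref{lem:formal}(ii) holds. In cohomology $c_i(E)=x^i$, so $R_{n,j}(E)=\rho\,x^{j-1}$ for a
constant $\rho$ depending only on $n$ and $j$. Apply Proposition \ref{prop:relations}(i) to
resolutions of the components of $Z$. Combined with Lemma \ref{lem:formal}(ii), it yields
\begin{equation}\label{eq:rec}
(j-1)!\,e_j(Z)+(j-2)!\,e_{j-1}(x\cap Z)+\rho\deg(x^{j-1}\cap Z)\equiv0 .
\end{equation}
By the induction hypothesis,
\[
(j-1)!\,e_j(Z)\equiv\bigl((-1)^ja_{j-1}-\rho\bigr)\deg(x^{j-1}\cap Z).
\]
If $j>n+1$, then $x^{j-1}=c_{j-1}(E)=0$ and we are done.

If $j\le n+1$, we compute $\rho$ on $\PP^n_\ZZ$. Take $\ov N=\ov{\OO(-1)}$, and let $\ov E$ be
the universal quotient of $\ov\OO^{n+1}$. These bundles satisfy (H3) and (H4). The
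Bott--Chern form of the tautological sequence is known \cite{Ta}, and it gives
\[
g_l=\tfrac12\Hh_{l-1}\,\ff\,\ch_{l-1}(E)\qquad(l\ge2).
\]
(For $l=2$ this says that $\PP^1$ has height $1/2$.) The line bundle $\ov\xi$ on $\PP(E)$ is
a metrized quotient of $\ov\OO^{n+1}$. Hence it is pulled back from an arithmetic variety of
dimension $n+1$, and $\ov\xi^{\,n-1+j}=0$. By (A3) and Lemma \ref{lem:formal}(ii), the
relation \eqref{eq:rec} holds on $\PP^n$ with $(g_l\mid\cdot\,)$ in place of $e_l$.
Evaluating it on a linear subspace gives
\[
-\rho\equiv(-1)^j\,\tfrac12(\Hh_{j-1}-\Hh_{j-2})=(-1)^j(a_j-a_{j-1}).
\]
This proves \eqref{eq:goal} for $l=j$.
\end{proof}

\section{Artin $L$-functions and applications}\label{sec:appl}

We first translate Theorem \ref{thm:main} into the form conjectured by Maillot and
R\"ossler.

\begin{theorem}\label{thm:MR}
Let $K$ be a totally real or CM field, Galois over $\QQ$. Let $A\to S$ be a $K$-family all
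of whose signatures $(r,s)$ satisfy $\min(r,s)\le1$. Let $l\ge2$, and let $\chi$ be the
character of an irreducible representation of $\Gal(K/\QQ)$ on which complex conjugation acts
by $(-1)^l$. Then \eqref{eq:MR} holds modulo $\ov\QQ\cdot\fL$ for every cycle $Z$ of dimension
$l-1$.
\end{theorem}

\begin{proof}
By Schur's lemma, the average of $\chi(\phi^{-i}\tau)$ over $\phi\in\Fr_p$ is
$\chi(\tau)\,\ov\chi(\Fr_p^i)/\chi(1)$. Multiplying \eqref{eq:main} by $\chi(\sigma)$ and
summing over $\sigma$, we get
\[
\sum_\sigma\chi(\sigma)\bigl(\hch_l(\ov H_\sigma)\mid Z\bigr)\equiv
\left(a_l+\frac1{\chi(1)}\frac{L'(\ov\chi,l)}{L(\ov\chi,l)}\right)\sum_\sigma\chi(\sigma)u(\sigma).
\]
Let $f_\chi$ be the Artin conductor. By the parity assumption and the value
$\Gamma'(l)/\Gamma(l)=\Hh_{l-1}-\gamma$, the functional equation gives
\[
\frac{L'(\ov\chi,l)}{L(\ov\chi,l)}=-\frac{L'(\chi,1-l)}{L(\chi,1-l)}-\log f_\chi
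-\chi(1)(\Hh_{l-1}-\gamma-\log2\pi).
\]
Substituting this yields \eqref{eq:MR}.
\end{proof}

For $\chi=1$ and $l=m+1$, the factor in \eqref{eq:MR} is the coefficient of $x^m/m!$ in
$R(x)$, divided by $-2\zeta(-m)$. The only value of this kind that entered the proof is the
one for $m=1$, in Lemma \ref{lem:curve}.

We next make the Hilbert--Blumenthal case explicit. Let $F$ be a totally real field of degree
$d$, not necessarily Galois. For embeddings $\sigma,\tau$ of $F$, put
\[
a_{\sigma\tau}=a_2\,\delta_{\sigma,\tau}
-\sum_p\sum_{i\ge1}\frac{\log p}{p^{2i}}\avg_{\phi\in\Fr_p}\delta_{\phi^i\sigma,\tau}.
\]
The functional equations of $\zeta_F$ and $\zeta$ give
\begin{equation}\label{eq:traces}
a_{\sigma\sigma}\equiv-\frac1d\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac12,\qquad
\sum_\tau a_{\sigma\tau}\equiv-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12 .
\end{equation}

\begin{corollary}
Let $A\to S$ be an $F$-family of relative dimension $d$. For every $1$-cycle $Z$ and every
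$\sigma$,
\[
\bigl(\wh c_1(\ov E_\sigma)^2\mid Z\bigr)\equiv\sum_\tau a_{\sigma\tau}\deg(c_1(E_\tau)\cap Z).
\]
In particular, this height belongs to $\fL$ when $Z$ is homologically trivial.
\end{corollary}

\begin{proof}
All signatures are $(1,1)$, and $\hch_2(\ov H_\sigma)=\wh c_1(\ov E_\sigma)^2$ by (H1).
\end{proof}

The last assertion is predicted by the conjecture of Esnault and Harris \cite{EH} that flat
automorphic bundles have torsion Chern classes in the Chow ring.

\begin{corollary}
Let $X$ be a connected Shimura variety of neat level attached to a totally indefinite division
quaternion algebra over $F$. Let $\ov\lambda$ be half the determinant of the Hodge bundle of the
universal abelian scheme of dimension $2d$. Then
\[
\frac{\langle\ov\lambda^{d+1}\rangle}{\deg\lambda^d}\equiv
-(d+1)\left(\frac13\frac{\zeta_F'(-1)}{\zeta_F(-1)}+\frac d6\frac{\zeta'(-1)}{\zeta(-1)}+\frac d4\right).
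\]
\end{corollary}

\begin{proof}
Write $\ov\lambda=\sum_\sigma\ov\ell_\sigma$, where $\ov\ell_\sigma=\frac12\wh c_1(\ov E_\sigma)$ and
$\sigma$ runs over the embeddings of $F$. Choose a quadratic CM extension $K/F$ inside the
quaternion algebra. Up to isogeny, the universal abelian scheme is a $K$-family of signature
$(1,1)$. As in Lemma \ref{lem:curve}, $\ov\ell_\sigma^2$ has the same heights modulo $\fL$ as
$\hch_2(\ov H_{\sigma'})$, for $\sigma'$ above $\sigma$. Theorem \ref{thm:main} and (A1) thus give
\[
\langle\ov\ell_\sigma^2P\rangle\equiv\sum_\tau a_{\sigma\tau}\deg(\ell_\tau P).
\]
Every monomial of $\ov\lambda^{d+1}$ contains a square, and $\ell_\tau^2=0$ in cohomology. Hence only
the monomials $\ov\ell_\sigma^2\prod_{\tau'\ne\tau}\ov\ell_{\tau'}$ contribute, each with the value
$a_{\sigma\tau}\deg\lambda^d/d!$. Their coefficient is $(d+1)!/2$ if $\tau=\sigma$, and $(d+1)!/6$
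otherwise. We conclude by \eqref{eq:traces}.
\end{proof}

\begin{remark}\label{rem:yuan}
Two known formulas, neither of which was used above, provide checks. For $d=2$, the last
expression agrees modulo $\fL$ with the one found by Bruinier, Burgos Gil and K\"uhn \cite{BBK}
for Hilbert modular surfaces. For a Shimura curve over $F$, only one real place has Hodge bundles
of non-zero degree. Theorem \ref{thm:main} then gives the ratio $a_{\sigma\sigma}$, and by
\eqref{eq:traces} this is Yuan's formula \cite[Thm.~1.1]{Yu} modulo $\fL$.
\end{remark}

\end{document}
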